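# Gradient blow-up of bounded Chaplygin flows and relativistic membranes: a counterexample to Majda's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Majda conjectured that an $H^s$ solution, $s>n/2+1$, of a totally linearly degenerate hyperbolic system stays regular unless the solution itself blows up. We give counterexamples for the Chaplygin gas and for the relativistic membrane equation, in every dimension $n\ge2$ and for every finite $s$. The data are radial, compactly supported perturbations of a constant state, of arbitrarily small amplitude. The solution stays in a compact subset of the state space, and its gradient blows up at a single point.

## 1. Introduction

### 1.1 The problem and previous results

We consider the Euler equations of a Chaplygin gas in $\mathbb R^n$,

$$\partial_t\rho+\operatorname{div}(\rho V)=0,\qquad \partial_t(\rho V)+\operatorname{div}(\rho V\otimes V)+\nabla p=0,\qquad p=p_0-1/\rho, \tag{1.1}$$

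and the relativistic membrane (timelike minimal surface) equation

$$\partial_t\Big(\frac{\phi_t}{W}\Big)-\operatorname{div}\Big(\frac{\nabla\phi}{W}\Big)=0,\qquad W=\sqrt{1-\phi_t^2+|\nabla\phi|^2}. \tag{1.2}$$

Both are totally linearly degenerate, so plane simple waves never steepen.

An $H^s$ solution of a symmetric hyperbolic system, $s>n/2+1$, can break down in two ways. It can leave every compact subset of the state space, or it can stay in such a set while its gradient becomes unbounded [18, Ch. 2]. Majda [18, p. 89] conjectured that linear degeneracy removes the second possibility:

> A totally linearly degenerate system typically has a global classical solution for data in $H^s$, $s>n/2+1$, unless the solution itself blows up in finite time.

The Chaplygin gas is the prototype for this conjecture. See [7, 11]; the latter paper, from August 2026, records the problem as unsolved.

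The known results for (1.1) and (1.2) are consistent with the conjecture.

- **Small data.** Small, smooth, localized irrotational data give global solutions. This is due to Christodoulou [5], Klainerman [15] and Alinhac [1], and for membranes to Brendle [3] and Lindblad [17]. Gao and Yin [11] allow weakly decaying data. Godin [12] and Hou and Yin [13] treat symmetric flows with variable entropy or vorticity. Wang and Zhou [22] treat radial membranes in the critical Sobolev space.
- **Short pulses.** Outgoing short pulses, which have large higher derivatives, give global solutions. This was proved by Wang and Wei [21] for (1.2), and by Ding, Xin and Yin for the 2D Chaplygin gas [7] and for 2D equations with higher order null conditions [8]. The blow-up theorem of [9] requires a null condition to fail, so it does not apply to (1.1) or (1.2).
- **Singularities.** The breakdown mechanisms known to us all leave the state space. Either the density concentrates [16], or the membrane degenerates as a timelike hypersurface [10, 14, 20, 23].

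### 1.2 Results

Fix integers $n\ge2$ and $k\ge1$, and a number $\varepsilon>0$.

**Theorem 1.** *There are a constant $C>1$ and a radial, hence irrotational, solution $(\rho,V)\in C^k([-1,0)\times\mathbb R^n)$ of (1.1) such that:*

*(a) $(\rho,V)=(1,0)$ for $|x|\ge C$, and $|\rho-1|+|V|\le\varepsilon$ at $t=-1$;*

*(b) $C^{-1}\le\rho\le C$ and $\rho|V|\le1-C^{-1}$, so the flow is uniformly subsonic;*

*(c) $|\partial_{t,x}^i(\rho,V)|\le C(|t|+|x|)^{-i}$ for $i\le k$;*

*(d) $\rho(t,0)$ has no limit as $t\uparrow0$, and $\limsup_{t\uparrow0}|t|\,|\operatorname{div}V(t,0)|>0$.*

**Theorem 2.** *There are a constant $C>1$ and a radial solution $\phi\in C^{k+1}([-1,0)\times\mathbb R^n)$ of (1.2) such that:*

*(a) $\phi=0$ for $|x|\ge C$, and $|\partial_{t,x}\phi|\le\varepsilon$ at $t=-1$;*

*(b) $|\nabla\phi|\le C$ and $|\phi_t|\le1-C^{-1}$, so the graph is uniformly timelike;*

*(c) $|\partial_{t,x}^{i+1}\phi|\le C(|t|+|x|)^{-i}$ for $i\le k$;*

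*(d) $\phi_t(t,0)$ has no limit as $t\uparrow0$, and $\limsup_{t\uparrow0}|t|\,|\phi_{tt}(t,0)|>0$.*

Given $s>n/2+1$, take $k\ge s$. Then $(\rho-1,V)\in C([-1,0);H^s)\cap C^1([-1,0);H^{s-1})$ is the unique classical solution with its data. It breaks down at $t=0$ with no concentration, no vacuum and no loss of hyperbolicity. So Majda's alternative fails in every $H^s$. Theorem 2 gives the same conclusion for $\partial\phi$.

The proof also yields a statement about $C^\infty$ solutions.

**Corollary 3.** *For each equation there is a sequence of $C^\infty$ solutions on $[-1,0]\times\mathbb R^n$ that satisfy (a)–(c) with a single constant $C$, and for which $\sup|\nabla V|$, respectively $\sup|\partial^2\phi|$, tends to infinity.*

Thus even for $C_c^\infty$ data, no Sobolev norm of the data, combined with a compact range for the solution, controls the gradient.

**What is not proved.** Our blow-up data are $C^k$ with $k$ arbitrary, but we do not obtain $C^\infty$ blow-up data. The data are small in $L^\infty$ but not in $H^s$, so the small-$H^s$ problem studied in [11] is not decided. We also do not claim that the blow-up is stable. We disprove the conjecture as an assertion about all $H^s$ data, and not a version restricted to generic data.

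### 1.3 Method

We prescribe the solution on the axis $x=0$ and solve with the radius $r$ as the evolution variable. In this direction the equations have a maximum principle. Bounded axis values therefore give a bounded solution, and we can make them oscillate infinitely often as $t\uparrow0$. The difficulty is to make the solution regular across the backward characteristic cone of the origin.

Put $m=(n-1)/2$. Incoming characteristics are compressed at a rate $\theta\ge0$ per unit of $\log r$. For the gas, $\theta=(n-1)\mathcal M^2/(1-\mathcal M^2)$, where $\mathcal M$ is the Mach number. Heuristically, an oscillation of unit amplitude at scale $r$ near the origin comes from a feature of the data of width $r^{1-\theta}$ and amplitude $r^{m+\theta}$. The data then have about $(m+\theta)/(1-\theta)$ derivatives.

There are self-similar solutions on whose backward cone $\theta$ is close to $1$, but their density tends to $0$ or $\infty$. We alternate long finite pieces of the two kinds. This keeps the density bounded above and below, and keeps the average of $\theta$ close to $1$.

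The correspondence between (1.1) and (1.2) is due to Bordemann and Hoppe [4]. Self-similarity up to a logarithmic shift, with finite regularity on the backward cone, appears in Christodoulou's naked singularities [6]. The high regularity available at a nearly degenerate sonic point is used for polytropic implosion in [19].

## 2. One system for both equations

Let $h=\exp$ or $h=\cosh$. For a pair of functions $w=(\alpha,\beta)$ of $(t,r)$, set

$$D_+=r\big(\partial_r+h(\beta)\partial_t\big),\qquad D_-=r\big(\partial_r-h(\alpha)\partial_t\big),$$

$$\delta=\alpha-\beta,\qquad S=m\sinh\delta,\qquad \theta=m(\cosh\delta-1),\qquad \sigma=\log r.$$

We study the system

$$D_+\alpha=-S,\qquad D_-\beta=S. \tag{2.1}$$

The integral curves of $D_+$ are the *outgoing rays*, and those of $D_-$ are the *incoming rays*. Along them $D_\pm=d/d\sigma$.

Put $\mu=(\alpha+\beta)/2$, $\xi=\delta/2$, $X=h(\mu)\cosh\xi$ and $Y=h'(\mu)\sinh\xi$. Since $h(\alpha)=X+Y$ and $h(\beta)=X-Y$, system (2.1) is equivalent to

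$$\mu_r+X\xi_t-Y\mu_t=0,\qquad \xi_r+X\mu_t-Y\xi_t+\frac mr\sinh2\xi=0. \tag{2.2}$$

Call a solution *regular* if $\mu$ and $\xi$ extend smoothly across $r=0$ as an even and an odd function of $r$, respectively.

**The gas ($h=\exp$).** Define

$$c=1/\rho=e^{-\mu}\cosh\xi,\qquad V=U\,x/r,\qquad U=e^{-\mu}\sinh\xi. \tag{2.3}$$

The radial form of (1.1) is

$$c_t+Uc_r-cU_r=2mcU/r,\qquad U_t+UU_r-cc_r=0.$$

We have $c-U=e^{-\alpha}$, $c+U=e^{-\beta}$ and $2cU=e^{-\alpha-\beta}\sinh\delta$. Subtracting and adding the two equations gives exactly (2.1).

**The membrane ($h=\cosh$).** Define $\phi$ by

$$\phi_t=\tanh\mu,\qquad \phi_r=-\sinh\xi/\cosh\mu. \tag{2.4}$$

The first equation of (2.2) is the compatibility condition for (2.4). Moreover $\phi_t/W=\sinh\mu/\cosh\xi$ and $\phi_r/W=-\tanh\xi$. So the second equation of (2.2) is (1.2) multiplied by $\cosh^2\xi$.

In both cases a regular solution of (2.1) gives a solution that is smooth in $(t,x)$, and a bound on $|w|$ gives property (b).

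**Derivatives.** For both choices of $h$ we have $h'(\alpha)-h'(\beta)=(h(\alpha)+h(\beta))\tanh\xi$. Also $S\tanh\xi=\theta$. Therefore

$$[D_-,D_+]=r\big[h(\alpha)+h(\beta)-S\big(h'(\alpha)-h'(\beta)\big)\big]\partial_t=(1-\theta)(D_+-D_-). \tag{2.5}$$

**Lemma 2.1.** *Let $\alpha_i=D_-^i\alpha$ and $\beta_i=D_+^i\beta$. For each $i\ge1$ there is a smooth function $F_i$ such that*

$$\begin{aligned}
D_-\beta_i&=\big[(i+1)(1-\theta)-m-1\big]\beta_i+F_i(\delta,\beta_1,\dots,\beta_{i-1}),\\
D_+\alpha_i&=\big[(i+1)(1-\theta)-m-1\big]\alpha_i+F_i(-\delta,\alpha_1,\dots,\alpha_{i-1}).
\end{aligned} \tag{2.6}$$

*Moreover, $r^i\partial_{t,r}^iw$ is a smooth function of $w,\alpha_1,\dots,\alpha_i,\beta_1,\dots,\beta_i$.*

*Proof.* We have $D_+\delta=-S-\beta_1$. By (2.5),

$$D_-\beta_1=(m+\theta)(-S-\beta_1)+(1-\theta)(\beta_1-S)=(1-m-2\theta)\beta_1-(m+1)S.$$

This is the case $i=1$. The identity

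$$D_-\beta_{i+1}=D_+D_-\beta_i+(1-\theta)(\beta_{i+1}-D_-\beta_i)$$

gives the induction step. The second equation follows by exchanging $(\alpha,D_+)$ with $(\beta,D_-)$.

By (2.1) and (2.6), any product of at most $i$ operators $D_\pm$ applied to $w$ is a smooth function of the listed quantities. Finally, $r\partial_t$ and $r\partial_r$ are combinations of $D_\pm$ with coefficients smooth in $w$. ∎

Equations (2.6) can be solved successively as *linear* ODEs along rays. This has the following consequence.

**(LD)** Suppose a smooth solution is evolved in $r$ or in $t$, with $w$ bounded and $r$ in a compact subset of $(0,\infty)$. Then its $C^i$ norm is bounded in terms of the $C^i$ norm of its data. By the standard local theory, the solution can be continued.

**Lemma 2.2 (maximum principle).** *Let $w$ be a smooth solution on a compact set $\Omega$. Suppose that from each point of $\Omega$, moving within $\Omega$ towards smaller $r$,*

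- *the outgoing ray reaches a point where $|\alpha|\le M$, and*
- *the incoming ray reaches a point where $|\beta|\le M$.*

*Then $|\alpha|,|\beta|\le M$ on $\Omega$.*

*Proof.* Suppose $M'=\max_\Omega\max(|\alpha|,|\beta|)>M$. By symmetry, assume $\alpha=M'$ at some point. Along the outgoing ray through that point,

$$D_+(M'-\alpha)=m\sinh(\alpha-\beta)\ge-m\sinh(M'-\alpha)\ge-C(M'-\alpha).$$

By hypothesis and continuity, $M'-\alpha>0$ at a point of this ray with smaller positive $r$. So it stays positive, a contradiction. ∎

## 3. Solving from the axis

Let $\eta\in C_c^\infty(\mathbb R)$. Parametrize the axis by $\tau$, with $t(\tau)=\int_0^\tau h(\eta)$. We seek a regular solution with

$$\alpha=\beta=\eta(\tau)\quad\text{at }(t(\tau),0). \tag{3.1}$$

For a bounded regular solution on the half-plane, each point lies on one outgoing ray and one incoming ray. Let $u\le v$ be the values of $\tau$ at which these rays meet the axis. The slopes $dt/dr$ of the two families have opposite signs and are bounded away from $0$ and $\infty$. Hence $(u,v)$ are global coordinates, with $r_u<0<r_v$. On the axis $u=v$ we have $r_v=1/2$.

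**Proposition 3.1.** *Problem (2.1), (3.1) has a regular solution on $\mathbb R\times[0,\infty)$ with the following properties.*

1. *$|\alpha|,|\beta|\le\sup|\eta|$.*
2. *If $\eta$ ranges over a family with common compact support and uniformly bounded derivatives of each order, the solutions are bounded in $C^\infty_{\rm loc}(\mathbb R\times[0,\infty))$.*
3. *The values of $(r,\alpha,\beta)$ at $(u,v)$ depend only on $\eta|_{[u,v]}$, and are the same for both choices of $h$.*
4. *For $\lambda>0$ and $\tau_0,b\in\mathbb R$, replacing the datum on an interval by $\eta((\tau-\tau_0)/\lambda)+b$ replaces $(r,\alpha,\beta)$ by $(\lambda r,\alpha+b,\beta+b)$, evaluated at $((u-\tau_0)/\lambda,(v-\tau_0)/\lambda)$.*

By property 3, a smooth function on any interval $I$ determines $(r,\alpha,\beta)$ for all $u\le v$ in $I$.

*Proof.* First let $h=\exp$, and regard $\eta$ as a function of $t$.

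*Approximate solution.* Substitute

$$\mu=\eta+\sum_{i\ge1}\mu_i(t)r^{2i},\qquad \xi=\sum_{i\ge0}\xi_i(t)r^{2i+1}$$

into (2.2). This determines $\xi_0,\mu_1,\xi_1,\dots$ in turn, because they occur with the nonzero factors $2i+1+2m$ (for $\xi_i$) and $2i$ (for $\mu_i$). All coefficients are supported in $\operatorname{supp}\eta$.

Borel's lemma gives a smooth $w^0$, compactly supported in $t$, with these Taylor series and the correct parities. It solves the system up to an error vanishing to infinite order at $r=0$. For a family as in property 2, the cutoffs in Borel's lemma can be chosen uniformly.

*Exact solution.* For small $r_*>0$, solve (2.1) for $r\ge r_*$ with $w=w^0$ at $r=r_*$. Lemma 2.2 bounds $\max(|\alpha|,|\beta|)$ by its supremum at $r=r_*$. By (LD), the solution exists for all $r\ge r_*$.

Let $z=w-w^0$ and $l\ge2$. The system is diagonal. As long as $r\le1$ and $\|z\|_{H^l(\mathbb R)}\le1$, the usual energy estimate gives

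$$\frac d{dr}\|z\|_{H^l}\le\frac{C_l}{r}\|z\|_{H^l}+C_{l,P}\,r^P\qquad\text{for every }P.$$

For $P\ge C_l$ this implies $\|z\|_{H^l}\le C_{l,P}\,r^{P+1}$. By continuity, these bounds hold on $[r_*,r_l]$ for some $r_l>0$ independent of $r_*$. Derivatives in $r$ are estimated from the equation, and (LD) gives uniform bounds for $r\ge r_l$ on compact sets.

Let $r_*\to0$ along a subsequence. The limit is a smooth solution on $r>0$ that differs from $w^0$ by a function vanishing to infinite order on the axis. It is therefore regular, and it has properties 1 and 2.

*Locality.* Let $w,\tilde w$ be regular solutions with the same values on a segment of the axis. Put $(z_1,z_2)=\tilde w-w$. Then

$$(\partial_r+e^\beta\partial_t)z_1=-\frac{\tilde S-S}{r}+O(|z_2|),\qquad (\partial_r-e^\alpha\partial_t)z_2=\frac{\tilde S-S}{r}+O(|z_1|).$$

Let $E(r)$ be the integral of $z_1^2+z_2^2$ over the slice at radius $r$ of the characteristic triangle of $w$ over that segment. The boundary terms in $E'$ are nonpositive. The singular terms contribute $-2r^{-1}\int(\tilde\delta-\delta)(\tilde S-S)\le0$. Thus $E'\le CE$ and $E(0)=0$, so $E=0$.

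This proves the dependence statement in property 3. Property 4 follows, because (2.1) is invariant under time translations and under $w\mapsto w(e^{-b}t/\lambda,r/\lambda)+(b,b)$.

*The case $h=\cosh$.* For the solution just constructed, define $T$ by

$$T_t=\tfrac12(1+c^2-U^2)=\tfrac12(1+e^{-2\mu}),\qquad T_r=U,\qquad T(0,0)=0.$$

The momentum equation is the compatibility condition. The function $T$ is smooth and even in $r$, and $(t,r)\mapsto(T,r)$ is a diffeomorphism of the half-plane. A direct computation gives $D_+T=r\cosh\beta$ and $D_-T=-r\cosh\alpha$, and $dT=\cosh\eta\,d\tau$ on the axis. So in the coordinates $(T,r)$ the same functions solve (2.1), (3.1) with $h=\cosh$, with the same rays. ∎

**Identities in null coordinates.** We have $D_+=\sigma_v^{-1}\partial_v$ and $D_-=\sigma_u^{-1}\partial_u$. Applying (2.5) to $v$ and to $u$ gives

$$D_-\log\sigma_v=D_+\log|\sigma_u|=\theta-1. \tag{3.2}$$

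The function $T$ satisfies

$$T_v=r_v\cosh\beta,\qquad T_u=-r_u\cosh\alpha. \tag{3.3}$$

By (3.2), $D_-\log r_v=\theta\ge0$, so $r_v\ge1/2$. Integrating (3.3) along the two rays that join $(u,v)$ to the axis gives

$$\int_{\rm in}(\cosh\alpha-1)\,dr+\int_{\rm out}(\cosh\beta-1)\,dr=\int_u^v\cosh\eta\,d\tau-2r. \tag{3.4}$$

These two facts show that

$$v-u\le2r\le\int_u^v\cosh\eta\,d\tau. \tag{3.5}$$

**Lemma 3.2.** *We have $|w|\le Cr^{-1/4}$, where $C$ depends only on $n$ and on upper bounds for $\sup|\eta|$ and $\int(\cosh\eta-1)\,d\tau$.*

*Proof.* By (3.4) and (3.5), $\int\alpha^2\,dr\le2\int(\cosh\eta-1)\,d\tau$ on every incoming ray. On such a ray $D_-\beta=-m\sinh\beta+O(|\alpha|)$. For $r\ge1$, integrating from radius $\sqrt r$ to radius $r$ gives

$$|\beta|\le Cr^{-m/2}+C\int_{\sqrt r}^r|\alpha|\,\frac{dr'}{r'}\le Cr^{-1/4},$$

by Cauchy–Schwarz and $m\ge1/2$. The estimate for $\alpha$ is symmetric. ∎

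## 4. Self-similar pieces and thin layers

Fix $0<\gamma<\sqrt n$. Since $(m+1)^2=m^2+n$, the number

$$\kappa=m+1-\sqrt{m^2+\gamma^2}$$

is positive. Dependence of constants on $n$ is not displayed from now on.

**Lemma 4.1.** *Let $\eta(\tau)=g\log(-\tau)$ for $\tau<0$, with $g=\pm\gamma$. There are constants $0<c_0\le1\le C_0$, depending only on $\gamma$, such that for $u\le v<0$,*

$$|S|\le\gamma,\qquad\theta\le1-\kappa,\qquad r\le C_0|u|,\qquad|\beta-\eta(u)|\le C_0.$$

*If $v\ge u/2$, then also $r\ge c_0|u|$.*

*Proof.* By Proposition 3.1(4), dilating $(u,v)$ by $\lambda$ multiplies $r$ by $\lambda$ and adds $g\log\lambda$ to $\alpha$ and $\beta$. Hence

$$u\sigma_u+v\sigma_v=1,\qquad u\beta_u+v\beta_v=g.$$

Put $y=-v\sigma_v>0$. Then $u\sigma_u=1+y$ and $(1+y)S-yD_+\beta=g$. Using (2.1) and (3.2), we obtain

$$D_+\delta=\frac{g-(1+2y)S}{y},\qquad D_+\log(1+y)=\theta-1.$$

On the axis $S=0$. Moreover $D_+\delta<0$ when $S=\gamma$, and $D_+\delta>0$ when $S=-\gamma$. So $|S|<\gamma$ everywhere, and $\theta=\sqrt{m^2+S^2}-m\le1-\kappa$.

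By scaling it remains to consider the ray $u=-1$. Along it, $\log(1+y)$ is positive and decreases at rate at least $\kappa$ in $\sigma$. Hence $\sigma$ is bounded above. Since $|D_+\alpha|\le\gamma$ and $\delta$ is bounded, $\alpha$ and $\beta$ remain bounded as $v\uparrow0$. The lower bound for $r$ follows from (3.5). ∎

The next lemma says that a thin layer of incoming rays, adjacent to a ray on which $\theta\le1-\kappa$, stays thin when followed outwards.

**Lemma 4.2.** *For every $M\ge1$ there is $\nu=\nu(\kappa,M)>0$ with the following property. Let $u_1<u_0<v_0\le v_1$, and suppose that*

- *$\theta\le1-\kappa$ and $|\delta|\le M$ on $[u_1,u_0]\times\{v_0\}$;*
- *$|\delta|\le M$ on $\{u_0\}\times[v_0,v_1]$;*
- *$\sigma(u_0,v_1)-\sigma(u_0,v_0)\le\nu$.*

*Put $s=\sigma(u,v_0)-\sigma(u_0,v_0)\ge0$. Then on $[u_1,u_0]\times[v_0,v_1]$,*

$$\sigma(u,v)-\sigma(u,v_0)\le1,\qquad|\beta(u,v)-\beta(u,v_0)|\le2Me^{-ms}+1.$$

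*Proof.* Use $s$ in place of $u$, and let a star denote the value at $(u,v_0)$. Let $\Delta(s)=\sigma(u,v_1)-\sigma_*$ be the width of the layer. We argue by continuity in $s$, assuming

$$|\delta|\le3M+2,\qquad\Delta\le\sqrt\nu.$$

All implied constants depend only on $M$.

Integrating (2.1) and (3.2) across the layer gives

$$\alpha-\alpha_*=O(\sqrt\nu),\qquad\partial_s\sigma=\sigma_u/(\sigma_u)_*=1+O(\sqrt\nu).$$

So $z=\beta-\beta_*$ satisfies $\delta=\delta_*-z+O(\sqrt\nu)$, and

$$\partial_sz=m\big[\sinh(\delta_*-z)-\sinh\delta_*\big]+O(\sqrt\nu),\qquad|z(0)|\le2M+O(\sqrt\nu).$$

Since $\sinh'\ge1$, both $|z|$ and $|\delta-\delta_*|$ are at most $2Me^{-ms}+O(\sqrt\nu)$. For small $\nu$ this gives the claimed bound on $z$, and it gives $|\delta|\le3M+1$.

By (3.2),

$$\partial_s\log\sigma_v=(\theta-1)\,\partial_s\sigma\le-\kappa+O(e^{-ms})+O(\sqrt\nu)\le O(e^{-ms})$$

when $\nu$ is small in terms of $\kappa$ and $M$. Integrating in $s$ and then in $v$ gives $\Delta(s)\le C\nu\le\sqrt\nu/2$. Both assumptions are improved, which proves the lemma. ∎

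## 5. The construction

### 5.1 The axis datum

Let $L\ge1$, let $N$ be a positive even integer, and let $(q_j)_{j\ge0}$ be an $N$-periodic sequence in $(0,1]$. These parameters are fixed in §5.3. Define

$$\lambda_0=1,\qquad\lambda_{j+1}=q_je^{-L}\lambda_j,\qquad b_j=a_j+(1-e^{-L})\lambda_j,\qquad a_{j+1}=b_j+\lambda_{j+1},$$

with $a_0$ chosen so that $a_j\uparrow0$. Then

$$\lambda_j/2\le|a_j|\le2\lambda_j.$$

With $\Lambda=\lambda_N$, we have $\lambda_{j+N}=\Lambda\lambda_j$ and $a_{j+N}=\Lambda a_j$.

Put $(\eta_j,g_j)=(0,-\gamma)$ for even $j$, and $(\eta_j,g_j)=(\gamma L,\gamma)$ for odd $j$. Define

$$\eta(\tau)=\eta_j+g_j\log\Big(1-\frac{\tau-a_j}{\lambda_j}\Big)\qquad\text{on }[a_j,b_j].$$

Then $\eta(a_j)=\eta_j$ and $\eta(b_j)=\eta_{j+1}$. Extend $\eta$ smoothly to $(-\infty,0)$ so that:

- on $[b_j,a_{j+1}]$ we have $|\eta-\eta_{j+1}|\le1$, and $\eta=\eta_{j+1}$ near the midpoint;
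- for $\tau\le a_0$ we have $|\eta|\le1$, and $\eta=0$ for $\tau\le a_0-1$;
- $\eta(\Lambda\tau)=\eta(\tau)$ for $a_0\le\tau<0$.

For $J\ge1$, let $\eta^J\in C_c^\infty(\mathbb R)$ equal $\eta$ up to the midpoint of $[b_{JN-1},a_{JN}]$ and vanish afterwards. Uniformly in $J$,

$$|\eta^J|\le B:=\gamma L+1,\qquad|\partial_\tau^i\eta^J|\le C_i\,\ell(\tau)^{-i},\qquad\text{where }\ell(\tau)=|\tau|+\Lambda^J. \tag{5.1}$$

In the rest of this section $w=w^J$ is the solution with axis datum $\eta^J$. Lemma 4.1 and $r_v>0$ give

$$r(a_j,v)\ge c_0\lambda_j\qquad\text{for }j<JN,\ v\ge b_j. \tag{5.2}$$

### 5.2 Passing through one piece

We say that $v\ge a_j$ has property $H_j(A,M)$ if

$$r(a_j,v')\le A\lambda_j\quad\text{and}\quad|\beta(a_j,v')-\eta_j|\le M\qquad\text{for all }v'\in[a_j,v].$$

Set $A_0=3C_0+5$.

**Lemma 5.1.** *For $A,M\ge A_0$ there is $q(A,M)\in(0,1]$, depending only on $\gamma,A,M$, with the following property. Suppose $j<JN$, $q_j\le q(A,M)$ and $Me^{-mL}\le1$. Then $H_{j+1}(A,M)$ implies $H_j(A_0,A_0)$.*

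It is essential that $A_0$ and $q(A,M)$ do not depend on $L$.

*Proof.* By Proposition 3.1(4), we may normalize so that

$$a_j=-e^L,\quad b_j=-1,\quad a_{j+1}=-1+q_j,\quad\lambda_j=e^L,\quad\lambda_{j+1}=q_j,\quad\eta_{j+1}=0,$$

and $\eta=g_j\log(-\tau)$ on $[a_j,b_j]$. Lemma 4.1 then applies for $a_j\le u\le v'\le-1$. In particular, on the ray $v'=-1$ we have $\theta\le1-\kappa$ and $|\delta|\le\gamma/m\le5\le M$.

Let $\nu=\nu(\kappa,2M)$. For $u_0\in(-2,-1)$ put $\zeta=\gamma\log|u_0|$ and $r_0=r(u_0,-1)$. Using (3.5), fix $u_0$, depending only on $\gamma$ and $M$, so close to $-1$ that

$$\zeta\le1,\qquad\cosh\zeta-1\le\nu,\qquad r_0\le c_0.$$

Also $r_0\ge(|u_0|-1)/2$. By Lemma 2.2 on the triangle over $[u_0,-1]$, we have $|\alpha|\le\zeta$ on $[u_0,-1]\times\{-1\}$.

Now let $v$ have property $H_{j+1}(A,M)$. We check the two remaining hypotheses of Lemma 4.2.

*Amplitude.* Consider the region

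$$\Omega=\{(u,v'):u_0\le u\le a_{j+1},\ \max(u,-1)\le v'\le v\}.$$

Followed towards smaller $r$, its outgoing rays reach either the ray $v'=-1$ or the axis segment $[-1,a_{j+1}]$. There $|\alpha|\le1$. Its incoming rays reach either that axis segment or the ray $u=a_{j+1}$. There $|\beta|\le M$. Lemma 2.2 gives $|\delta|\le2M$ on $\Omega$, and in particular on $\{u_0\}\times[-1,v]$.

*Width.* Let $T$ be the function in (3.3) for the normalized solution, shifted to vanish at the axis point $\tau=-1$. Put $\Psi=T+r$. Then

$$\Psi_v=(1+\cosh\beta)\,r_v\ge2r_v,\qquad\Psi_u=(\cosh\alpha-1)\,|r_u|\ge0.$$

Integrating along $v'=-1$ gives

$$\Psi(u_0,-1)\ge-(\cosh\zeta-1)r_0\ge-\nu r_0.$$

Integrating along the axis to $a_{j+1}$, and then along $u=a_{j+1}$, gives

$$\Psi(u_0,v)\le\Psi(a_{j+1},v)\le Kq_j,\qquad K=\cosh1+A(1+\cosh M).$$

Hence $2\big(r(u_0,v)-r_0\big)\le\nu r_0+Kq_j$. Choose $q(A,M)$ so small that $Kq(A,M)\le\nu(|u_0|-1)/2$. Then

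$$\sigma(u_0,v)-\sigma(u_0,-1)\le\frac{r(u_0,v)-r_0}{r_0}\le\nu.$$

*Conclusion.* Apply Lemma 4.2 on $[a_j,u_0]\times[-1,v]$, with $2M$ in place of $M$. At $u=a_j$ we have $s\ge\log(c_0e^L/r_0)\ge L$. So for $-1\le v'\le v$,

$$r(a_j,v')\le eC_0\lambda_j,\qquad|\beta(a_j,v')-\eta_j|\le C_0+4Me^{-mL}+1\le C_0+5.$$

For $a_j\le v'\le-1$ the required bounds are part of Lemma 4.1. ∎

### 5.3 Choice of parameters

Let $\omega=1/(k+2)$. Choose the parameters in the following order.

1. Put $\gamma=\sqrt n-\omega/3$. This fixes $c_0$, $A_0$ and $q'=q(A_0,A_0)$.
2. Choose $L\ge1$ so large that, with $B=\gamma L+1$,
$$\sqrt n\,\log\frac{A_0}{c_0q'}+2A_0\le\frac{\omega L}3,\qquad(A_0+B)e^{-mL}\le1.$$
3. Put $A_1=A_0+2e^B$, $M_1=A_0+B$ and $q''=q(A_1,M_1)$.
4. Choose an even $N$ so large that
$$L+\log\frac{A_0}{c_0q''}\le\frac{\omega LN}3.$$
5. Put $q_j=q''$ if $N$ divides $j+1$, and $q_j=q'$ otherwise.

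The exceptional ratio $q''$ lets us start the induction in Lemma 5.1 from a crude bound. It is used only once in every $N$ steps, so its average cost is small.

### 5.4 The main estimate

For a segment $\Gamma$ of a ray, write $|\Gamma|$ for its length in $\sigma$. Integrals over $\Gamma$ are taken in the direction of increasing $\sigma$.

**Proposition 5.2.** *For every $R$ there is a constant $C$, independent of $J$ and $v$, such that every segment $\Gamma$ of the incoming ray $v$ lying in $\{\ell(v)/8\le r\le R\}$ satisfies*

$$\int_\Gamma(1-\theta)\,d\sigma\le\omega|\Gamma|+C.$$

*Proof.* Let $p$ be the largest integer in $[0,J]$ with $a_{pN}\le v\le\Lambda^p$. Then $\ell(v)\ge\Lambda^{p+1}/2$. If there is no such $p$, or if $p\le1$, then $\ell(v)\ge\Lambda^2/2$. In that case $|\Gamma|$ is bounded and the claim follows from $\theta\ge0$. So assume $p\ge2$.

We have $v-a_{pN}\le3\Lambda^p$ and $\eta_{pN}=0$. By (3.5) and Proposition 3.1(1), $v$ has property $H_{pN}(A_1,M_1)$. Since $q_{pN-1}=q''$, Lemma 5.1 and downward induction give $H_j(A_0,A_0)$ for every $j<pN$. At the later exceptional steps we use that $H_j(A_0,A_0)$ implies $H_j(A_1,M_1)$. Together with (5.2), this gives

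$$c_0\lambda_j\le r(a_j,v)\le A_0\lambda_j,\qquad|\beta(a_j,v)-\eta_j|\le A_0\qquad(0\le j<pN). \tag{5.3}$$

For $j\le pN-2$, let $\Gamma_j$ be the part of the ray with $a_j\le u\le a_{j+1}$. Recall that $D_-\beta=S$ and $|\eta_{j+1}-\eta_j|=\gamma L$. So (5.3) gives

$$|\Gamma_j|\le L+\log\frac{A_0}{c_0q_j},\qquad\int_{\Gamma_j}|S|\,d\sigma\ge\gamma L-2A_0.$$

By Cauchy–Schwarz,

$$(m+1)(m+\theta)=\sqrt{m^2+n}\,\sqrt{m^2+S^2}\ge m^2+\sqrt n\,|S|.$$

Equivalently,

$$1-\theta\le\frac{\sqrt n}{m+1}\big(\sqrt n-|S|\big).$$

Note that $\sqrt n\le m+1$. If $N$ does not divide $j+1$, choices 1 and 2 therefore give

$$\int_{\Gamma_j}(1-\theta)\,d\sigma\le(\sqrt n-\gamma)L+\sqrt n\,\log\frac{A_0}{c_0q'}+2A_0\le\frac{2\omega L}3.$$

If $N$ divides $j+1$, the integral is at most $|\Gamma_j|\le\omega LN/3$, by choice 4.

For $0\le i\le p-2$, call the part of the ray with $a_{iN}\le u\le a_{(i+1)N}$ a *period*. The integral of $1-\theta$ over one period is at most $\omega LN\le\omega\log(1/\Lambda)$. By (5.3), any $l$ consecutive periods have total length at least $l\log(1/\Lambda)-\log(A_0/c_0)$. This proves the estimate for the union of the complete periods contained in $\Gamma$.

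The rest of $\Gamma$ consists of at most:

- two incomplete periods;
- a piece with $u\le a_0$, on which $c_0\le r\le R$;
- a piece with $u\ge a_{(p-1)N}$, on which $\Lambda^{p+1}/16\le r\le A_0\Lambda^{p-1}$.

These have bounded total length, and $1-\theta\le1$ on them. ∎

## 6. Proof of the theorems

Fix either choice of $h$. Let $Z^J$ denote the physical unknown given by $w^J$ through (2.3) or (2.4), that is, $(\rho,V)$ or $\partial_{t,x}\phi$. All constants in this section are independent of $J$.

**Step 1: estimates near the axis.** Fix $\tau_0$ and put $\ell_0=\ell(\tau_0)$. By (5.1), the functions $\tau\mapsto\eta^J(\tau_0+\ell_0\tau)$ have uniformly bounded derivatives of every order on $|\tau|\le1/2$. Multiply them by a cutoff supported there and equal to $1$ for $|\tau|\le1/4$, and apply Proposition 3.1(2)–(4). On the triangle over $|\tau-\tau_0|\le\ell_0/4$ we obtain

$$|\alpha_i|+|\beta_i|\le C_i,\qquad|\partial_{t,x}^iZ^J|\le C_i\,\ell_0^{-i}. \tag{6.1}$$

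The Cartesian estimate uses the parities of $\mu$ and $\xi$.

By (3.5), estimate (6.1) applies with $\tau_0=v$ at every point where $r\le\ell(v)/8$. It applies with $\tau_0=u$ at every point where $r\le\ell(u)/8$.

**Step 2: estimates along incoming rays.** Fix $R$, and let $1\le i\le k+1$. Then $(i+1)\omega\le1$. By Proposition 5.2, the coefficient in (2.6) satisfies

$$\int_\Gamma\big[(i+1)(1-\theta)-m-1\big]\,d\sigma\le C-m|\Gamma|$$

on every segment $\Gamma$ of the ray $v$ in $\{\ell(v)/8\le r\le R\}$. Integrate (2.6) outwards from $\sigma_0=\log(\ell(v)/8)$, where (6.1) holds. This gives

$$|\beta_i(\sigma)|\le C+C\int_{\sigma_0}^\sigma e^{-m(\sigma-\sigma')}\,\big|F_i(\delta,\beta_1,\dots,\beta_{i-1})\big|\,d\sigma'.$$

Since $|\delta|\le2B$, induction on $i$ shows that $\beta_1,\dots,\beta_{k+1}$ are uniformly bounded on $\{r\le R\}$.

**Step 3: the full estimate for $t\le0$.** We claim that

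$$|\partial_{t,x}^iZ^J|\le C(|t|+r)^{-i}\qquad\text{for }t\le0,\ r\le R,\ i\le k+1. \tag{6.2}$$

At such a point $u\le0$ and $|t(u)|=|t|+(t-t(u))$. The values of $h$ lie in $[e^{-B},e^B]$, so $|u|$ is comparable to $|t|+r$.

If $r\le\ell(u)/8$, then (6.2) follows from (6.1).

Otherwise $\ell(u)/8\le r\le C|u|$, and $r$ is comparable to $|t|+r$. The outgoing ray from radius $\ell(u)/8$ to the point then has bounded length in $\sigma$. So (6.1) and (2.6) bound $\alpha_1,\dots,\alpha_{k+1}$ at the point. By Step 2 and Lemma 2.1, $|\partial_{t,r}^iw^J|\le Cr^{-i}$ there, which gives (6.2).

**Step 4: small initial amplitude.** The functions $\eta^J$ are bounded by $B$ and supported in $[a_0-1,0]$. By Lemma 3.2, $|w^J|\le Cr^{-1/4}$.

By locality, $w^J=0$ wherever $v\le a_0-1$. At time $t=-t_0$ this includes all $r\le e^{-B}t_0-C$. Thus $\sup_r|w^J(-t_0,r)|\to0$ as $t_0\to\infty$, uniformly in $J$. Fix $t_0$ so large that every $w$ of at most this size gives a physical state within $\varepsilon$ of the constant one.

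**Step 5: compact support.** Take $\chi\in C_c^\infty((2,5))$ with $0\le\chi\le1$ and $\chi=1$ on $[3,4]$. For large $R_1$, solve (2.1) forwards in $t$ with data

$$\tilde w^J(-t_0,r)=\chi(r/R_1)\,w^J(-t_0,r).$$

As long as both components are bounded by $B+1$, the characteristic speeds are at most $e^{B+1}$, and the source terms are $O(1/R_1)$ for $r\ge R_1$. Choose $R_1$ large in terms of $B$ and $t_0$. A continuity argument then shows that, up to $t=0$, the components stay bounded by $B+1$ and the support stays in $[R_1,6R_1]$.

By (LD), $\tilde w^J$ exists and is smooth on $[-t_0,0]$. By (LD) and Step 3 with $R=6R_1$, it is bounded in $C^{k+1}$ uniformly in $J$.

For large $R_1$, finite speed of propagation gives $\tilde w^J=w^J$ for $|r-\frac72R_1|\le R_1/4$ and $-t_0\le t\le0$. Use $w^J$ for $r\le\frac72R_1$ and $\tilde w^J$ for $r\ge\frac72R_1$. This defines a regular solution that vanishes for $r\ge6R_1$. For the membrane, normalize $\phi$ to vanish there.

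Now rescale $(t,x)$, and $\phi$ in the membrane case, by the factor $1/t_0$. We obtain $C^\infty$ solutions on $[-1,0]\times\mathbb R^n$. They satisfy (a), (b) and (c), with (c) valid up to order $k+1$, uniformly in $J$.

**Step 6: the limit.** By the Arzelà–Ascoli theorem, the physical unknowns converge along a subsequence in $C^k_{\rm loc}([-1,0)\times\mathbb R^n)$. The limit is a solution satisfying (a)–(c).

Before the final rescaling, its axis values are $\alpha=\beta=\eta(\tau)$ at $t=\int_0^\tau h(\eta)$. In particular $|t|$ is comparable to $|\tau|$. On the axis,

$$\rho=e^\eta,\qquad\operatorname{div}V=-e^{-\eta}\eta'\qquad\text{for the gas},$$

$$\phi_t=\tanh\eta,\qquad\phi_{tt}=\eta'/\cosh^3\eta\qquad\text{for the membrane}.$$

At the points $\tau=a_j\uparrow0$, the values of $\eta$ alternate between $0$ and $\gamma L$, and

$$|\eta'(a_j)|=\frac{\gamma}{\lambda_j}\ge\frac{\gamma}{2|a_j|}.$$

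This proves (d), and hence Theorems 1 and 2.

The smooth solutions of Step 5 converge along the subsequence, locally together with their first derivatives, to a solution whose gradient is unbounded. This proves Corollary 3. ∎
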